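\documentclass[10pt]{amsart}
\usepackage{amssymb,amscd}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Int}{\operatorname{int}}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
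\title{Resolution of analytic and generic smooth maps to b-fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real analytic map between compact manifolds with corners, which is a
submersion on a dense set, is shown to become a b-fibration after an iterated
blow-up of its range and a modification of its domain. The construction is
global and leaves the regular values untouched, although the corresponding
statement for blow-ups without corners is known to be false. The same
conclusion is obtained for an open dense set of smooth maps between closed
manifolds, whenever the dimension of the domain is at least that of the range.

It follows that the push-forward of a smooth density under any of these maps is
polyhomogeneous on a blow-up of the range, and that kernels which are
polyhomogeneous on arbitrary analytic blow-ups of products can be composed. A
global rectilinearization theorem for subanalytic sets is also obtained.
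\end{abstract}
\maketitle

\section*{Introduction}
{\renewcommand{\theequation}{I.\arabic{equation}}

A b-fibration is a map of manifolds with corners along which asymptotic
expansions can be integrated: by the push-forward theorem of Melrose \cite{Me1},
the fiber integral of a polyhomogeneous density is again polyhomogeneous. The
maps which occur in analysis usually fail to be b-fibrations, and the standard
remedy is to blow up the domain and the range until they are. This has been done
by hand, one problem at a time, the triple spaces used to compose operators
being the best known instance. The general problem is formulated in \cite{Gr}.
Here such resolutions are constructed for real analytic maps and for generic
smooth maps.

Kottke and Melrose \cite{KM} gave a systematic construction of resolved spaces
when all the degeneracy is carried by exponents at the boundary, that is, under a
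surjectivity or transversality hypothesis on the b-differentials. Without such a
hypothesis the sets to be blown up are not given in advance, and in the range
they are a priori only subanalytic. Finding them is the subject of this paper.

A map will be called a \emph{simple b-fibration} if, in suitable coordinates
centered at any point and at its image, it has the form
\begin{equation}\label{E:simple}
(x,z,t)\longmapsto(\rho,t),\qquad \rho_j=\prod_{i\in A_j}x_i .
\end{equation}
Here the $x_i$ and $\rho_j$ are the boundary defining functions, $z$ and $t$ are
tangential variables, and the $A_j$ are disjoint nonempty sets of indices. An
\emph{iterated blow-up} is a finite composite of radial blow-ups of closed
p-submanifolds and of generalized boundary blow-ups in the sense of \cite{KM};
the latter include the extraction of roots of boundary defining functions. A
\emph{modification} is a surjective b-map of compact manifolds with corners which
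maps the interior of its domain diffeomorphically onto an open set. A
\emph{resolution} of $f:X\to Y$ is a commutative diagram
\begin{equation}\label{E:resolution}
\begin{CD}
\wt X @>{\alpha}>> X\\
@V{\wt f}VV @VV{f}V\\
\wt Y @>{\beta}>> Y
\end{CD}
\end{equation}
in which $\beta$ is an iterated blow-up, $\alpha$ is a modification and $\wt f$
is a simple b-fibration. We write $Y^\circ$ for the set of interior points of $Y$
which are regular values of the restriction of $f$ to the interior of every
boundary face of $X$, including $X$ itself. It is open and dense.

\begin{thma}
Let $f:X\to Y$ be a real analytic map of compact real analytic manifolds with
corners which is a submersion on a dense subset of $X$. Then $f$ has a real
analytic resolution for which $Y^\circ\subset\beta(\Int\wt Y)$ and
$\Int X\cap f^{-1}(Y^\circ)\subset\alpha(\Int\wt X)$.
\end{thma}

Applied to the disjoint union of two such maps with a common range, this makes
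them b-transversal, so that the theory of fiber products in \cite{KM} becomes
available for them. An arbitrary smooth map need not have a resolution, but most
do.

\begin{thmb}
Let $X$ and $Y$ be compact smooth manifolds without boundary, with
$\dim X\geq\dim Y$. There is an open dense subset of $C^\infty(X,Y)$, containing
every stable map, whose elements have smooth resolutions.
\end{thmb}

The analytic consequences are as follows. Call a function or density, defined
almost everywhere on an analytic manifold with corners, \emph{resolvable} if its
pull-back to some analytic modification is polyhomogeneous.

\begin{thmc}
\begin{enumerate}
\item[(i)] If $f$ is as in Theorem A or Theorem B, the push-forward of every
smooth density on $X$ is polyhomogeneous on $\wt Y$, with integral exponents and
with each logarithm occurring to a power at most $\dim X-\dim Y$.
\item[(ii)] Sums and products of resolvable functions are resolvable. If $f$ is
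as in Theorem A, then $f^*$ preserves resolvable functions and $f_*$ preserves
integrable resolvable densities.
\item[(iii)] If $K_1$ and $K_2$ are square integrable resolvable kernels on
$X_1\times X_2$ and $X_2\times X_3$, then the kernel of their composite is
polyhomogeneous on an iterated blow-up of $X_1\times X_3$.
\end{enumerate}
\end{thmc}

The method also applies to the images of maps of arbitrary rank.

\begin{thmd}
Given finitely many subanalytic subsets of a compact real analytic manifold $Y$,
there is an analytic iterated blow-up $\wt Y\to Y$ in which the preimage of each
of them is a union of interiors of boundary faces (of codimension $\geq0$).
\end{thmd}

Local forms of Theorems A and D are known. The flattening and rectilinearization
theorems of Hironaka \cite{Hi1}, and the monomialization theorems of Cutkosky
\cite{Cu} and of Belotto da Silva and Bierstone \cite{BB}, use finitely many
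sequences of blow-ups of open subsets. For manifolds without corners this cannot
be avoided: Bierstone and Parusi\'nski \cite{BP} found a proper analytic map whose
fibers cannot be made equidimensional by global blow-ups of the range. The fibers
of a b-fibration are equidimensional, so the corners in Theorem A are essential.
Once the end points of an arc have been replaced by spheres, the arc is a closed
submanifold, and it can be blown up without regard to its analytic continuation.
Parametric integrals of subanalytic functions are described piecewise in
\cite{CLR,CM}; Theorem C is global and allows smooth amplitudes. Theorem B may be
compared with the triangulation of generic maps in \cite{Ve}.

For algebraic maps the analogue of Theorem A is the weak toroidalization theorem
of Abramovich and Karu \cite{AK,ADK}, refined in \cite{ALT} and \cite{ATW1}. These
results use properness over the complex numbers, which the complexification of a
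real analytic map lacks. From \cite{ATW1} we take the plan of principalizing the
ideal of the graph by modifying the base and the total space in turn. The
invariant and the weighted centers are versions of those of McQuillan \cite{Mc}
and of Abramovich, Temkin and W\l odarczyk \cite{ATW2}, in the logarithmic and
foliated forms of \cite{Qu} and \cite{ABTW}. The new point concerns the base. The
invariant is computed at real points only, and along the worst fibers it determines
a finite-valued analytic system of ideals on the base, from which closed centers can
be extracted. We do not prove that $\alpha$ in \eqref{E:resolution} can be taken to
be an iterated blow-up, and the resolution is not canonical.

Section \ref{S:corners} fixes notation and recalls what is needed from \cite{KM},
and Section \ref{S:fib} reduces b-submersions to simple b-fibrations. Systems of
ideals are treated in Section \ref{S:systems} and the invariant is defined in
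Section \ref{S:inv}. The blow-ups of the base and of the total space which improve
it are constructed in Sections \ref{S:base} and \ref{S:total}. Theorems A and D are
proved in Section \ref{S:maps}, Theorem B in Section \ref{S:generic} and Theorem C
in Section \ref{S:push}.
}

\section{Manifolds with corners}\label{S:corners}

We follow the terminology of \cite{Me2,KM}. A \emph{manifold} is a compact manifold
with corners whose boundary hypersurfaces are embedded. It may be disconnected, and
except for the range $Y$ its components may have different dimensions. Until Section
\ref{S:generic} everything is real analytic. The local ring $\cO_p$ consists of the
convergent power series in coordinates centered at $p$, and its ideals are closed in
the topology defined by the maximal ideal $\fm_p$.

A \emph{boundary monomial} is a product of non-negative integral powers of local
boundary defining functions. All b-maps are interior b-maps, so they pull back
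boundary monomials to boundary monomials. A b-map $\pi:W\to Y$ is a
\emph{b-submersion} if its b-differential is everywhere surjective. The b-vector
fields in the kernel then form a locally free sheaf $\cD=\cD_{W/Y}$. Given a second
b-submersion $W'\to Y'$, a b-map $\phi:W'\to W$ covering a b-map $Y'\to Y$ is
\emph{fiberwise b-\'etale} if its b-differential identifies $\cD_{W'/Y'}$ with
$\phi^*\cD_{W/Y}$.

To a boundary face $F$ of $W$ is attached the cone $\sigma_F$ freely generated by the
hypersurfaces containing $F$, and a b-map acts linearly on these cones through its
boundary exponents. We use two results of \cite{KM}. Their proofs involve only
monomial charts, rational powers of positive functions and the implicit function
theorem, so they hold in the analytic category.

\begin{enumerate}
\item[(K1)] \cite[\S6]{KM} A rational simplicial subdivision of the cones
$\sigma_F$, compatible with faces, together with a choice of a nonzero lattice vector
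on each ray, defines a \emph{generalized boundary blow-up}. It is a modification with
bijective b-differential, and the cones of the new manifold are those of the
subdivision, generated by the chosen vectors. A b-map lifts to such blow-ups of its
domain and range if it maps each of the resulting monoids of the domain into one of
those of the range.
\item[(K2)] \cite[\S\S5, 10, 11]{KM} If $\pi:W\to Y$ and $\beta:Y'\to Y$ are
b-transversal, there is a manifold $W'$, with b-maps to $W$ and $Y'$, whose interior is
the fiber product of the interiors and whose b-tangent spaces are the fiber products of
the b-tangent spaces.
\end{enumerate}

If $\pi$ is a b-submersion then (K2) applies to every b-map $\beta$. In that case
$W'\to Y'$ is a b-submersion and $W'\to W$ is fiberwise b-\'etale; if $\beta$ is a
modification then so is $W'\to W$. We call $W'$ a \emph{pull-back} of $W$.

We also need weighted blow-up; see \cite{Pa,LM}. Let $C$ be a closed p-submanifold,
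given locally by the vanishing of coordinates $u_1,\dots,u_c$, some of which may be
boundary defining functions. Assign positive integral weights $n_i$ to the $u_i$, and
suppose that the resulting filtration of $\cO$ by weighted order of vanishing is
globally defined. The \emph{weighted blow-up} is given locally by
\begin{equation}\label{E:weighted}
u_i=r^{n_i}\hat u_i,\qquad
(r,\hat u)\sim(s^{-1}r,s^{n_1}\hat u_1,\dots,s^{n_c}\hat u_c),\quad s>0,
\end{equation}
where $r\geq0$, $\hat u\neq0$, $\hat u_i\geq0$ if $u_i$ is a boundary defining
function, and the other coordinates are unchanged. Charts are obtained by setting one
$\hat u_i$ equal to $\pm1$. These local models glue, because $r^{-m}g$ is analytic in
$(r,\hat u)$ and the other coordinates whenever $g$ has weighted order at least $m$. The
blow-down map is a modification.

\section{Simple b-fibrations}\label{S:fib}

\begin{lem}\label{L:product}
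Let $\pi:W\to Y$ be a b-submersion. Suppose that $y_1,\dots,y_k\in\fm_p$ and that
$\det(V_iy_l)(p)\neq0$ for some $V_1,\dots,V_k\in\cD_p$. Then near $p$ there is a product
decomposition $W=\R^k\times S$, with $y$ the first projection, such that $\pi$ factors
through a b-submersion $S\to Y$. In particular $\cD$ is spanned by the $\pa_{y_i}$ and
by $\cD_S=\cD_{S/Y}$.
\end{lem}

\begin{proof}
After taking linear combinations we have $V_iy_l=\delta_{il}$. Set $S=\{y=0\}$ and use
the map $(s,p')\mapsto\exp(s_1V_1)\cdots\exp(s_kV_k)p'$. The flows preserve the boundary
faces and the fibers of $\pi$.
\end{proof}

The next result is the combinatorial step of \cite{AK}. It is simpler here because roots
of boundary defining functions may be taken freely.

\begin{prop}[Flattening]\label{P:flat}
Every b-submersion $\pi:W\to Y$ lifts to a simple b-fibration between generalized boundary
blow-ups of $W$ and $Y$. The blow-down map of $W$ is fiberwise b-\'etale.
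\end{prop}

\begin{proof}
Each cone of $Y$ is a coordinate face of the vector space generated by all the boundary
hypersurfaces. Cutting by finitely many rational hyperplanes in this space, and
triangulating, we obtain a simplicial subdivision in which the image of each cone
$\sigma$ of $W$ is a union of cones. Subdivide the cones of $W$ into the sets
$\sigma\cap\pi_*^{-1}(\tau)$, with $\tau$ in this subdivision. The image of such a set is
$\pi_*(\sigma)\cap\tau$, which is convex and a union of faces of $\tau$, hence a face. So
every ray is mapped onto a ray or to $0$. Triangulate without adding rays, by successive
star subdivision at the existing ones.

On each ray of the base choose a sufficiently divisible lattice vector. On each ray above
it we may then choose the lattice vector which is mapped to this one; on the remaining
rays choose any. By (K1), $\pi$ lifts to the corresponding blow-ups, and the lift is a
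b-submersion with the pulled back sheaf $\cD$.

Since generators are mapped to generators or to $0$, the lift satisfies
$\pi^*\rho_j=a_j\prod_{i\in A_j}x_i$ near any point, with $a_j>0$ and disjoint nonempty
$A_j$. Absorb $a_j$ into one of the $x_i$. By surjectivity of the b-differential, the
tangential coordinates $t$ of the base pull back to functions with independent
differentials on the smallest face through the point. This gives \eqref{E:simple}.
\end{proof}

\section{Systems of ideals}\label{S:systems}

The ideals which arise on the base are finite in number at each point, but they can be
permuted by monodromy, and distinct ones can coincide at nearby points. Their product is
therefore not a coherent sheaf.

\begin{defn}
A \emph{system of ideals} on a real or complex manifold assigns to each point $q$ a finite
set $\cJ_q$ of nonzero proper ideals of $\cO_q$, with the following property. For $q'$
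near $q$, the set $\cJ_{q'}$ consists of those germs at $q'$ of (representatives of) the
elements of $\cJ_q$ which are proper. The \emph{support} is $\{q:\cJ_q\neq\emptyset\}$.
\end{defn}

We use Hironaka's principalization theorem in the following form \cite{BM2,Wl}. Let $\cK$
be a coherent ideal on a complex manifold, not zero on any component, and let $E$ be a
simple normal crossings divisor. Over a relatively compact open set there is a finite
sequence of blow-ups after which $\cK$ is locally generated by a monomial in the
exceptional divisors. The centers are smooth, possibly of codimension one, lie over the
zero set of $\cK$, and have normal crossings with $E$ and the earlier exceptional divisors.
The sequence is canonical, so it commutes with an antiholomorphic involution preserving the
data.

The following is close to Hironaka's Chow lemma \cite{Hi2}. We give a proof in order to
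control the centers.

\begin{prop}\label{P:systems}
For a system of ideals on a manifold $Y$ there is a finite sequence of radial blow-ups of
closed p-submanifolds, lying over the support, after which every ideal of the system is
locally generated by a boundary monomial.
\end{prop}

\begin{proof}
Extend $Y$ slightly across its boundary and complexify. This gives a complex manifold $U$
with a conjugation, and a normal crossings divisor $E$ extending $\pa Y$. Two local
presentations of the system which agree at a point agree in a complex neighborhood of it,
so the system extends to $U$ after shrinking. We shrink $U$ further without comment.

Set $T_k=\{q\in U:\#\cJ_q\geq k\}$, and for a subset $\tau\subset\cJ_q$ put
\[
B_\tau=\sum_{J\in\tau}J+\sum_{J\neq J'\in\tau}(J:J')\cap(J':J).
\]
Near $q$ the zero set of $B_\tau$ is the set where the elements of $\tau$ remain proper and
distinct. Thus $T_k$ is locally the union of the zero sets of the $B_\tau$ with $\#\tau=k$.

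Suppose that $U'\to U$ is a sequence of blow-ups over $T_1$ after which the ideals of the
system are principal away from the preimage of $T_k$. For $k=1$ we may take $U'=U$. At a
point $q'\in U'$ over $q$, let $J^\circ$ be the quotient of $J\cO_{q'}$ by the greatest
common divisor of its elements, and set
\[
\cK_{q'}=\bigcap_{\tau\subset\cJ_q,\ \#\tau=k}
\Big(\prod_{J\in\tau}J^\circ+B_\tau^M\cO_{q'}\Big).
\]
These stalks form a coherent ideal. Indeed, at a nearby point each $\tau$ either gives a
$k$-element subset of the system or contributes the unit ideal, and all $k$-element subsets
arise in this way; repetitions do not affect an intersection. The zero set of $\cK$ lies
over $T_k$.

If $q\in T_k\setminus T_{k+1}$, the only subset is $\tau=\cJ_q$. The zero set of
$P=\prod J^\circ$ then lies locally in that of $B_\tau\cO_{q'}$, so $\cK_{q'}=P$ for large
$M$. One $M$ serves at all such points, by compactness and because an increasing chain of
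coherent ideals, here $(P:B_\tau^M)$, is locally stationary. Now principalize $\cK$. If a
product of nonzero ideals in a local domain is principal then so is each factor, so we have
passed from $k$ to $k+1$.

After finitely many steps all the ideals are principal. Their intersection is coherent and
principal, and once it has been made a monomial, so has each of them.

All the centers are invariant under conjugation. Replace each blow-up by the radial blow-up
of the real points of its center. Inductively, the resulting manifolds with corners map to
the real points of the complex blow-ups, locally as closed orthants whose walls are exactly
the components of the total divisor. By the normal crossings property the next center
therefore defines a closed p-submanifold, and at the end monomials in the divisor are
boundary monomials.
\end{proof}

\section{The invariant}\label{S:inv}

Fix a b-submersion $\pi:W\to Y$, an upper bound $m$ for the rank of $\cD$, and a coherent
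ideal $\cI$ on $W$ which does not vanish on any open set. A \emph{filtration} of $\cO_p$ is a
decreasing family of ideals $R_a$, $a\in\Q$, with $R_a=\cO_p$ for $a\leq0$ and
$R_aR_b\subset R_{a+b}$. It is \emph{trivial} if $1\in R_a$ for some, and hence every, $a>0$.
Sequences of numbers are ordered lexicographically.

\begin{defn}
Let $w=(w_1,\dots,w_j)$, $j\leq m$, be a non-increasing sequence of non-negative rational
numbers, and put $s_h=w_1+\dots+w_h$. Then $R^w$ is the smallest filtration of $\cO_p$ such
that $\cI_p\subset R^w_1$ and, for every $h\leq j$,
\begin{equation}\label{E:det}
\det(V_ig_l)_{i,l\leq h}\in R^w_{a_1+\dots+a_h-s_h}
\quad\text{whenever } V_i\in\cD_p,\ g_l\in R^w_{a_l}.
\end{equation}
\end{defn}

An element of $R^w_a$ is produced by finitely many operations, so it belongs to $R^w_a$ at all
nearby points. We write $w|j=(w_1,\dots,w_j)$ for the truncation of a longer sequence.

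\begin{lem}\label{L:lower}
Let $w$ have length $m$ and nonzero entries $w_1,\dots,w_k$. Suppose that there are
$y_j\in R^{w|j}_{w_j}$ and $V_i\in\cD_p$, for $i,j\leq k$, with
$V_iy_j\equiv\delta_{ij}$ modulo $y_j$. Then $R^{w'}$ is trivial for every $w'<w$ of length $m$.
\end{lem}

\begin{proof}
Let $j\leq k$ be the first index with $w'_j<w_j$. Then $R^{w|j}\subset R^{w'}$, so
$\det(V_iy_l)_{i,l\leq j}\in R^{w'}_{w_j-w'_j}$. This determinant is congruent to $1$ modulo
$y_1,\dots,y_j$, which also have positive degree in $R^{w'}$.
\end{proof}

\begin{prop}[Local structure]\label{P:structure}
If $\cI_p\neq\cO_p$, there is a least sequence $w=\inv(p)$ of length $m$ for which $R^w$ is
nontrivial at $p$. Let $w_1,\dots,w_k$ be its nonzero entries. Near $p$ there is a decomposition
$W=\R^k\times S$ as in Lemma \ref{L:product}, with $y_j\in R^{w|j}_{w_j}$, and
\begin{equation}\label{E:structure}
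R^w_a=\sum_{\lambda}y^\lambda N_{a-\lambda\cdot w}\,\cO .
\end{equation}
Here $N$ is a filtration of $\cO_S$ by coherent $\cD_S$-invariant ideals, generated by the $N_a$
with $a$ in the finite set $\cA=\{1-\lambda\cdot w>0:\lambda\in\Z_{\geq0}^k\}$.

Put $\inv(p)=\infty$ if $\cI_p=\cO_p$. Then $\inv(p')\geq\inv(p)$ for $p'$ near $p$. For given $m$,
the set of all possible values of $\inv$ contains no infinite increasing sequence.
\end{prop}

\begin{proof}
We construct $w_j$ and $y_j$ recursively. Suppose that $w_1,\dots,w_{j-1}>0$ and
$y_i\in R^{w|i}_{w_i}$, $i<j$, have been found, with a decomposition $W=\R^{j-1}\times S$. For
$g\in\cI_p$ set $g_\lambda=\pa_y^\lambda g|_{y=0}$, regarded also as a function on $W$. For
$u\in\cO_{S,p}$ let $\nu(u)\leq\infty$ be the least number of elements of $\cD_S$ which must be
applied to $u$ to obtain a unit. Assume inductively that
\begin{equation}\label{E:induct}
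\lambda\cdot w+w_{j-1}\,\nu(g_\lambda)\geq1\quad\text{for all $g$ and $\lambda$}.
\end{equation}
This holds for $j=1$ with $w_0=1$. Define
\begin{equation}\label{E:wj}
w_j=\max\Big\{\frac{1-\lambda\cdot w}{\nu(g_\lambda)}:\ g\in\cI_p,\ \lambda\cdot w<1\Big\}.
\end{equation}
Only finitely many $\lambda$ occur, so the maximum exists, and $w_j\leq w_{j-1}$ by
\eqref{E:induct}.

Let $R=R^{w|j}$. Applying \eqref{E:det} to the functions $y_1,\dots,y_{i-1},u$ and the fields
$\pa_{y_1},\dots,\pa_{y_i}$ shows that $\pa_{y_i}R_a\subset R_{a-w_i}$ for $i<j$. Using
$y_1,\dots,y_{j-1},u$ and $\pa_{y_1},\dots,\pa_{y_{j-1}},V$ shows that $VR_a\subset R_{a-w_j}$ for
$V\in\cD_S$. Restriction to $y=0$ preserves $R_a$, since
\begin{equation}\label{E:taylor}
u|_{y=0}\equiv\sum_{|\lambda|<M}\frac{(-y)^\lambda}{\lambda!}\,\pa_y^\lambda u\mod (y)^M
\end{equation}
and $(y)^M\subset R_a$ for large $M$. Hence $g_\lambda\in R_{1-\lambda\cdot w}$.

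If $w_j>0$, choose $g$ and $\lambda$ attaining the maximum, and $V_1,\dots,V_\nu\in\cD_S$, with
$\nu=\nu(g_\lambda)$, such that $V_1\cdots V_\nu g_\lambda$ is a unit. Then
$y_j=V_2\cdots V_\nu g_\lambda$ vanishes at $p$ and lies in $R_{w_j}$, and $V_1y_j$ is a unit. By
Lemma \ref{L:product}, $S=\R\times S'$ with $y_j$ as first coordinate. For any $g$ and $\lambda$ we
have $\nu(g_\lambda)\leq i+\nu'(g_{(\lambda,i)})$, where $\nu'$ refers to $S'$. Together with
\eqref{E:wj} this gives \eqref{E:induct} for the next step.

The recursion stops after $k\leq m$ steps, when either $w_{k+1}=0$ or $\cD_S=0$; we complete $w$ by
zeros. Then $\nu(g_\lambda)=\infty$ whenever $\lambda\cdot w<1$. Let $N$ be the filtration generated
by the $g_\lambda$ and all their $\cD_S$-derivatives, placed in degree $1-\lambda\cdot w$. It is
nontrivial at $p$, and finitely many of these elements generate it near $p$. By the preceding
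estimates the right side of \eqref{E:structure} is contained in $R^w_a$. Conversely, the right side
defines a filtration which contains $\cI$ in degree $1$, by Taylor's formula. On it $\pa_{y_i}$ lowers
degrees by at most $w_i$ and $\cD_S$ preserves them. A determinant is alternating and $\cO$-linear in
the vector fields, so \eqref{E:det} holds. This proves \eqref{E:structure} near $p$, and $R^w$ is
nontrivial at $p$.

By Lemma \ref{L:lower}, $R^{w'}$ is trivial near $p$ for all $w'<w$. So $w$ is least, and
$\inv\geq w$ near $p$. Finally, once $w_1,\dots,w_{j-1}$ are fixed, \eqref{E:wj} confines $w_j$ to a
set with no infinite increasing sequence.
\end{proof}

\begin{lem}\label{L:pullback}
If $\phi:W'\to W$ is fiberwise b-\'etale, the filtrations of the ideal $\cI\cO_{W'}$ are
$R^w\cO_{W'}$, for all $w$ of any length. In particular its invariant is $\inv\circ\phi$.
\end{lem}

\begin{proof}
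A frame of $\cD_{W/Y}$ lifts to a frame of $\cD_{W'/Y'}$, so it suffices to check that
$R^w\cO_{W'}$ satisfies \eqref{E:det}. Take functions $g_lu_l$ with $g_l\in R^w_{a_l}$ and
$u_l\in\cO_{W'}$. By the Leibniz rule and Laplace expansion, $\det(V_i(g_lu_l))$ is an
$\cO_{W'}$-combination of terms
\begin{equation}\label{E:laplace}
\det(V_ig_l)_{i\in L',\,l\in L}\ \prod_{l\notin L}g_l,\qquad \#L'=\#L\leq h .
\end{equation}
These have degree at least $\sum a_l-s_{\#L}\geq\sum a_l-s_h$.
\end{proof}

Suppose now that $\cI\neq\cO$. By compactness $\inv$ attains a least value. In the next two sections
$w$ denotes this value, $R=R^w$, and
\[
Z=\{p:\inv(p)=w\}=\{p:R\text{ is nontrivial at }p\},
\]
which is a compact set.

\section{Blow-up of the base}\label{S:base}

We say that $R$ is \emph{monomial} if near each point of $Z$ it is generated by functions
$y_j\in R^{w|j}_{w_j}$ as in Lemma \ref{L:product}, in degrees $w_j$, together with finitely many
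boundary monomials (possibly none) in positive degrees.

\begin{prop}\label{P:base}
Let $\pi$ be a simple b-fibration. There is a sequence of radial blow-ups $Y'\to Y$, with centers
over $\pi(Z)$, such that $R$ is monomial on a pull-back of $W$ to $Y'$.
\end{prop}

\begin{proof}
Let $p\in Z$ and $q=\pi(p)$. In Proposition \ref{P:structure} the map $S\to Y$ has the form
\eqref{E:simple}. Call an index $i$ \emph{horizontal} if it lies in no $A_j$, and call an exponent $\mu$
\emph{reduced} if each $A_j$ contains an $i$ with $\mu_i=0$. Every $u\in\cO_{S,p}$ has a unique expansion
\begin{equation}\label{E:expansion}
u=\sum_{\mu\text{ reduced}}\ \sum_\kappa x^\mu z^\kappa\,u_{\mu\kappa}(\rho,t),
\qquad u_{\mu\kappa}\in\cO_{Y,q}.
\end{equation}

We claim that $x^\mu u_{\mu\kappa}\in N_a$ if $u\in N_a$. The sheaf $\cD_S$ contains the $\pa_{z_l}$, and
the fields $\sum c_ix_i\pa_{x_i}$ with constant coefficients such that $\sum_{i\in A_j}c_i=0$ for all $j$.
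By \eqref{E:taylor} in the variables $z$, and since $N_a$ is closed, $\pa_z^\kappa u|_{z=0}\in N_a$. The
fields of the second kind act diagonally on $\cO_{S,p}/\fm_p^M$, and distinct reduced $\mu$ give distinct
joint eigenvalues. So $x^\mu u_{\mu\kappa}\in N_a+\fm_p^M$ for all $M$, which proves the claim. Using
closedness again, $N_a$ is generated by finitely many elements $x^{\mu^l}g_l$ with $g_l\in\cO_{Y,q}$.

For $a\in\cA$ and reduced $\mu$ set
\[
J(p,a,\mu)=\{g\in\cO_{Y,q}:\ x^\mu\pi^*g\in R_a\}.
\]
This ideal does not depend on the choice of $y$, of $S$ or of the boundary defining functions. By
\eqref{E:structure} the condition is equivalent to $x^\mu g\in N_a$, so $N_a$ is generated by the ideals
$x^\mu J(p,a,\mu)$. Taking the coefficient of $x^\mu$ in \eqref{E:expansion} gives
\begin{equation}\label{E:J}
\begin{gathered}
J(p,a,\mu)=\big(\rho^{c^l}g_l:\ \mu^l_i\leq\mu_i\text{ for all horizontal }i\big),\\
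c^l_j=\max_{i\in A_j}\max(\mu^l_i-\mu_i,0),
\end{gathered}
\end{equation}
since $\rho^{c^l}$ is the least monomial in $\rho$ for which $x^{\mu^l}$ divides $\rho^{c^l}x^\mu$. In
particular there are only finitely many such ideals at $p$. At a nearby point $p'\in S$ the same elements
generate $N_a$, and \eqref{E:J} holds with only those indices $i$ for which $x_i(p')=0$. Two consequences
follow.

First, let $p'\in Z$ be near $p$ and let $\mu'$ be reduced at $p'$. Extend $\mu'$ to an exponent $\mu$ by zeros
on those $A_j$ for which $\rho_j(\pi(p'))\neq0$, and by large values at all other new indices. Then $\mu$ is
reduced at $p$, and $J(p',a,\mu')$ is the germ of $J(p,a,\mu)$ at $\pi(p')$.

Second, let $\mu$ be reduced at $p$ and let $q'\in Y$ be near $q$. Let $p'\in S$ be the point over $q'$ at which
$z$ and the horizontal $x_i$ vanish, and $x_i=\rho_j(q')^{1/\#A_j}$ for $i\in A_j$. The restriction $\mu'$ of $\mu$
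to the coordinates vanishing at $p'$ is reduced there, and the germ of $J(p,a,\mu)$ at $q'$ is $J(p',a,\mu')$. If
this germ is proper then $R$ is nontrivial at $p'$, so $p'\in Z$.

Now let $\cJ_q$ be the set of nonzero proper ideals among the $J(p,a,\mu)$ with $p\in Z\cap\pi^{-1}(q)$. Finitely
many of the above neighborhoods cover $Z\cap\pi^{-1}(q)$, and by compactness of $Z$ they also cover
$Z\cap\pi^{-1}(q')$ for $q'$ near $q$. The two consequences therefore show that $\cJ$ is a system of ideals on $Y$,
with support in $\pi(Z)$. Let $Y'\to Y$ be given by Proposition \ref{P:systems}.On a pull-back of $W$, each nonzero ideal $x^\mu J(p,a,\mu)$ is locally generated by a boundary monomial. By Lemma
\ref{L:pullback}, the filtration there is generated by these monomials and the pull-backs of the $y_j$, which retain
the required properties.
\end{proof}

\section{Blow-up of the total space}\label{S:total}

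\begin{prop}[Increase of the invariant]\label{P:total}
Suppose that $R$ is monomial. There is a modification $W'\to W$, composed of a generalized boundary blow-up and of
weighted blow-ups with centers over $Z$, such that $W'\to Y$ is a b-submersion and $\cI\cO_{W'}$ is locally the product
of a boundary monomial and a coherent ideal $\cI'$ whose invariant is everywhere greater than $w$.
\end{prop}

\begin{proof}
Cover $Z$ by finitely many neighborhoods in which $R$ is generated by the $y_j$ and by monomials $x^{\mu^l}$ in degrees
$a_l$. The exponents $\mu^l/a_l$ are linear functions on the cones of $W$. Cut the cones by all the hyperplanes on which
two of them agree, triangulate, and apply (K1). By Lemma \ref{L:pullback} we may then assume that at each point of $Z$,
either there are no monomials, or one of the $\mu^l/a_l$, which we call $\gamma$, is componentwise less than or equal to
the others. We use the decomposition of Lemma \ref{L:product}, with the $x_i$ independent of $y$.

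The component $\gamma_H$ of $\gamma$ at a hypersurface $H$ is intrinsic, being the infimum of $\ord_H(u)/a$ over the
boundary monomials $u\in R_a$, $a>0$. Locally $Z$ is $\{y=0\}$ if there are no monomials, and $\{y=0,\ x^\gamma=0\}$
otherwise. Hence
\[
Z_H=\{p\in Z\cap H:\text{ there are monomials at $p$ and }\gamma_H>0\}
\]
is a closed p-submanifold, locally equal to $\{y=0,\ x_H=0\}$, on which $\gamma_H$ is locally constant. The filtration
generated by $R$ and by $x_H$ in degree $1/\gamma_H$ is globally defined near $Z_H$. It is the filtration by weighted order
in which $y_j$ has weight $w_j$ and $x_H$ has weight $1/\gamma_H$. Multiply the weights by a common denominator $d$ and
perform the weighted blow-up \eqref{E:weighted}. With $e=r^d$, where $r$ is a local defining function of the new face,
\[
y_j=e^{w_j}\hat y_j,\qquad x_H=e^{1/\gamma_H}\hat x .
\]
Degrees in all our filtrations may be taken in $d^{-1}\Z$. Since $\cI\subset R_1$, the ideal $\cI$ lifts to $e\,\cI'$ with
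$\cI'$ coherent.

In the variables of \eqref{E:weighted}, $e^{w_j}\pa_{y_j}=\pa_{\hat y_j}$ and $x_H\pa_{x_H}=\hat x\pa_{\hat x}$. Modulo the
generator of the scaling action, $r\pa_r$ is a combination of these fields. So, together with the remaining coordinate b-vector
fields of $S$, they form a frame of the new b-tangent bundle. It follows that the map to $Y$ is still a b-submersion, and that
its sheaf $\cD'$ is spanned by the $e^{w_j}\pa_{y_j}$ and the lift of $\cD_S$.

Denote the filtrations of $\cI'$ by $R'$. We claim that at each point of the new face, for every $j\leq m$,
\begin{equation}\label{E:transform}
R^{w|j}_a\subset e^a\,{R'}^{\,w|j}_a,\qquad a\geq0 .
\end{equation}
The germs downstairs whose lifts lie in the right side form a filtration containing $\cI$ in degree $1$, so it is enough to verify
\eqref{E:det} for this filtration. We may take the $V_i$ from a frame consisting of the $\pa_{y_i}$ and elements of $\cD_S$. The
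determinant of size $h$ is then $e^{-s}\det(V_i'(e^{b_l}g_l))$, where $s\leq s_h$, $V'_i\in\cD'$ and $g_l\in{R'}^{\,w|j}_{b_l}$.
Since $V_i'e\in e\cO$, this is $e^{\sum b_l-s}$ times a combination of the terms \eqref{E:laplace}. The claim follows.

In particular $\hat y_j\in{R'}^{\,w|j}_{w_j}$. Moreover $e^{w_i}\pa_{y_i}\hat y_j\equiv\delta_{ij}$ modulo $\hat y_j$, so by Lemma
\ref{L:lower} the new invariant is at least $w$. It is greater than $w$ at the points of the new face where some $\hat y_j\neq0$, since
${R'}^{\,w}$ is trivial there. At the other points of this face we may normalize $\hat x=1$. By \eqref{E:transform}, ${R'}^{\,w}$ contains
the filtration generated by the $\hat y_j$ and the monomials $x^{\mu^l}/e^{a_l}$. That filtration contains $\cI'$ in degree $1$ and
satisfies \eqref{E:det}, because b-vector fields preserve monomial ideals. So the two are equal.

Thus the new filtration is again monomial, with least exponent that of $x^\gamma/x_H^{\gamma_H}$. This exponent vanishes at the new face and
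is unchanged at the other hypersurfaces, and the lift of $H$ does not meet the new set $Z$ above $Z_H$. Away from the new face nothing has
changed. After treating in turn the lifts of the finitely many original hypersurfaces, only the part of $Z$ without monomials remains.

This part is a closed p-submanifold, locally $\{y=0\}$, with $k\geq1$ because $\cI$ does not vanish on an open set. Blow it up with the weights
$dw_j$. The same computation applies with $x_H$ omitted. Now some $\hat y_j$ is nonzero at every point of the new face, so the invariant is
everywhere greater than $w$.
\end{proof}

\section{Resolution of analytic maps}\label{S:maps}

\begin{thm}[Principalization over a base]\label{T:principal}
Let $\pi:W\to Y$ be a b-submersion and $\cI$ a coherent ideal on $W$ which does not vanish on any open set. Then $\pi$ has a resolution
$\wt\pi:\wt W\to\wt Y$ such that $\cI\cO_{\wt W}$ is locally generated by a boundary monomial.
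\end{thm}

\begin{proof}
If $\cI\neq\cO$, apply Propositions \ref{P:flat}, \ref{P:base} and \ref{P:total} in turn, and call this a \emph{round}. The first two steps
preserve the least value of the invariant, by Lemma \ref{L:pullback}. The third removes a boundary monomial from the ideal and increases the least
value. The rank of $\cD$ does not change. By Proposition \ref{P:structure} the ideal becomes the unit ideal after finitely many rounds, and the
factors which were removed pull back to boundary monomials. Finally apply Proposition \ref{P:flat} once more.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $n=\dim Y$; we may assume that $n\geq1$. Take $W=X\times Y$ with its projection to $Y$, and let $\cI$ be the ideal of the graph $\Gamma$ of $f$.
Let $\epsilon=(1,\dots,1,0,\dots,0)$, with $n$ ones. At a point of $\Gamma$ over $Y^\circ$, the ideal $\cI$ has $n$ generators to which Lemma
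\ref{L:product} applies, so $\inv=\epsilon$ there. The part $\Gamma^\circ$ of the graph which lies in $\Int X\times Y^\circ$ is dense in $\Gamma$, since
$f$ is open on a dense set.

Carry out rounds for as long as the least value of the invariant is less than $\epsilon$. Inductively, $Z$ lies over the complement of $Y^\circ$, and so
do all the centers of the radial and weighted blow-ups. Over $Y^\circ$ the steps are therefore fiberwise b-\'etale, and the ideal is merely pulled back. We
arrive at a b-submersion $W'\to Y'$ with $\inv\geq\epsilon$ everywhere, such that $Y^\circ$ is an open dense subset of $\Int Y'$ and $\Int X\times Y^\circ$ is
an open dense subset of $\Int W'$.

Let $X'$ be the closure of $\Gamma^\circ$ in $W'$ and let $p\in X'$. By semicontinuity $\inv(p)=\epsilon$, so Proposition \ref{P:structure} gives
$W'=\R^n\times S$ near $p$, with $S$ connected. The points of $\Gamma^\circ$ near $p$ have invariant $\epsilon$. They therefore lie in the common zero set in $S$
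of the $N_a$, $a>0$. Since $\dim S=\dim\Gamma^\circ$, they form an open subset of $S$, and so these ideals vanish identically. Hence $\inv=\epsilon$ on all of $S$.
The interior points of $S$ over $Y^\circ$ are dense in $S$, because $S\to Y'$ is a b-submersion, and they belong to $\Gamma^\circ$ since the invariant is finite there.
Thus $X'=S$ near $p$.

It follows that $X'$ is a closed p-submanifold, transversal to all the boundary faces, and that $X'\to Y'$ is a b-submersion. The projection $X'\to X$ is a b-map.
It identifies $\Int X'=\Gamma\cap\Int W'$ with an open subset of $X$ containing $\Int X\cap f^{-1}(Y^\circ)$, and by compactness it is surjective. Applying Proposition
\ref{P:flat} to $X'\to Y'$ completes the resolution.
\end{proof}

\begin{proof}[Proof of Theorem D]
We may assume that $\dim Y\geq1$. The frontier of a nonempty subanalytic set has smaller dimension than the set, so every subanalytic set is a Boolean combination of
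closed ones. It therefore suffices to treat finitely many closed sets $B_i$. By the uniformization theorem \cite[Theorem 0.1]{BM1}, $B_i=f_i(X_i)$ for an analytic map
$f_i$ defined on a compact analytic manifold $X_i$.

Apply Theorem \ref{T:principal} to $W=\bigsqcup X_i\times Y$ and the ideal of the graphs. The part $\wt W_i$ of $\wt W$ over $X_i\times Y$ maps to $X_i\times\wt Y$ with
dense compact image, so this map is surjective. Hence the preimage of $B_i$ in $\wt Y$ is the image of the zero set of $\cI\cO_{\wt W_i}$, which is a union of boundary
hypersurfaces. By \eqref{E:simple} and compactness, each of these is mapped onto a boundary hypersurface or onto a component of $\wt Y$.
\end{proof}

\begin{cor}\label{C:dominate}
Let $X_1,\dots,X_s\to Y$ be modifications and let $f:X\to Y$ be as in Theorem A, with $X$ possibly empty. Then $f$ has a resolution for which $\wt Y\to Y$ factors
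through each $X_i$ by a b-map.
\end{cor}

\begin{proof}
Apply Theorem A to the disjoint union of all these maps. The simple b-fibration $\wt X_i\to\wt Y$ has fibers of dimension zero, so it is a proper local diffeomorphism.
It is one-to-one over a dense set, hence a diffeomorphism.
\end{proof}

\section{Generic smooth maps}\label{S:generic}

In this section maps are smooth unless stated otherwise, and spaces of maps carry the Whitney topology. We use three standard results.

\begin{enumerate}
\item[(M1)] Let $X$ and $Y$ be compact and without boundary. For $f$ in a dense subset of $C^\infty(X,Y)$, the maps of finite singularity type, there are an open ball
$B\subset\R^k$ about $0$ and an infinitesimally stable map $F:X\times B\to Y\times B$ of the form $F(x,u)=(f_u(x),u)$, with $f_0=f$ \cite[Chapters III, IV]{GWPL}.
\item[(M2)] If $F$ is proper and infinitesimally stable, every $G$ close to $F$ equals $\psi\circ F\circ\phi$ for diffeomorphisms $\phi$ and $\psi$ which tend to the
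identity as $G\to F$ \cite{Ma}.
\item[(M3)] Every smooth manifold without boundary has a real analytic structure, and analytic maps between analytic manifolds are dense among smooth maps
\cite[Chapter 2]{Hs}.
\end{enumerate}

The critical set of a stable map meets each fiber in a finite set. By the rank theorem it is then nowhere dense when the dimension of the domain is at least that of the
range, and the same holds for any transversal pull-back of the map.

\begin{proof}[Proof of Theorem B]
By (M3), a stable map $X\to Y$ is equivalent to an analytic one, so it has a resolution by Theorem A. Stable maps form an open set. It remains to show that every $f$ as
in (M1) is a limit of interior points of the set of maps which have resolutions.

By (M2) and (M3), $F$ is analytic for suitable analytic structures on $X\times B$ and $Y\times B$. Let $h$ be a close analytic approximation to $|u|^2$, and let $c>0$ be a small
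regular value of both $h$ and $h\circ F$. Then $Y_1=\{h\leq c\}$ and $X_1=F^{-1}(Y_1)$ are compact analytic manifolds with boundary, and $\Int Y_1$ contains $Y\times B'$ for a
smaller ball $B'$ about $0$. Let $\wt F:\wt X_1\to\wt Y_1$ be the resolution of $F:X_1\to Y_1$ given by Theorem A.

Consider all the boundary faces, including those of codimension zero, of the manifolds and of the centers which occur in the iterated blow-up $\wt Y_1\to Y_1$. These are finitely
many compact manifolds mapping to $Y_1$. Call a closed submanifold $M\subset\Int Y_1$ \emph{good} if it is transversal to all of these maps and to $F$. This is an open condition
on $M$. The slice $Y\times\{u\}$ is always transversal to $F$, so by Sard's theorem it is good for almost every $u\in B'$.

Let $M$ be good. At every stage, local defining functions of $M$ pull back to part of a system of tangential coordinates, and at a point of the next center they may be taken among
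the coordinates along that center. Each blow-up is a product in these variables. So the preimage $\wt M\subset\wt Y_1$ is an iterated blow-up of $M$. The same functions may be taken
among the variables $t$ in \eqref{E:simple}, so $\wt F^{-1}(\wt M)\to\wt M$ is a simple b-fibration. The interior of $\wt F^{-1}(\wt M)$ is mapped diffeomorphically onto an open
subset of $F^{-1}(M)$. This subset contains the preimage of the regular values of $F:F^{-1}(M)\to M$, which is dense, so the map is a modification. Thus $F:F^{-1}(M)\to M$ has a
resolution.

Now let $Y\times\{u\}$ be good and let $g$ be close to $f_u$. Using a cut-off in the parameter, choose a parameter-preserving map $G$, close to $F$, which restricts to $g$ over $u$. By
(M2), $G=\psi\circ F\circ\phi$ with $\psi$ close to the identity. Then $g$ is equivalent to the restriction of $F$ over $M=\psi^{-1}(Y\times\{u\})$, and $M$ is good. So all maps near
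$f_u$ have resolutions, and we may let $u\to0$.
\end{proof}

\section{Push-forward and composition}\label{S:push}

We recall the two theorems of \cite{Me1}; see also \cite{Gr}. Polyhomogeneous functions pull back to polyhomogeneous functions under b-maps. A polyhomogeneous b-density pushes forward under
a b-fibration to a polyhomogeneous b-density, provided its exponents have positive real part at the hypersurfaces which are not mapped into the boundary. For a simple b-fibration, the index
set at a hypersurface of the range is the extended union of the index sets at the hypersurfaces above it.

\begin{proof}[Proof of Theorem C]
In a resolution \eqref{E:resolution}, $\alpha$ and $\beta$ are diffeomorphisms outside sets of measure zero. So $\beta^*f_*\omega=\wt f_*\alpha^*\omega$ for an integrable density $\omega$.

(i) If $\omega$ is smooth then so is $\alpha^*\omega$, since the Jacobian of $\alpha$ does not change sign on the interior of a component. As a b-density it has positive integral exponents and
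no logarithms. By a partition of unity we may assume that it is supported in a chart \eqref{E:simple}. There $\#A_j$ hypersurfaces lie above $\rho_j=0$, so the power of $\log\rho_j$ is at most
$\#A_j-1\leq\dim X-\dim Y$.

(ii) By Corollary \ref{C:dominate} and the pull-back theorem, finitely many resolvable functions on $Y$ are polyhomogeneous on one and the same $\wt Y$. This gives the statement on sums and
products. As $\wt Y$ may be chosen to be the base of a resolution of $f$, it also shows that their pull-backs are polyhomogeneous on $\wt X$.

Next let $\omega$ be integrable, and polyhomogeneous on a modification $\alpha_1:X_1\to X$. Apply Theorem A to $f\circ\alpha_1$. The pull-back of $\omega$ to $\wt X_1$ is an integrable
polyhomogeneous b-density, so all the nonzero terms in its expansions have exponents with positive real part. The push-forward theorem shows that $f_*\omega$ is polyhomogeneous on the iterated
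blow-up $\wt Y$.

(iii) Fix smooth positive densities $\omega_i$ on the $X_i$. By (ii), the density $K_1K_2\,\omega_1\omega_2\omega_3$ on $X_1\times X_2\times X_3$ is resolvable, and it is integrable by the
Cauchy--Schwarz inequality. By the proof of (ii), its push-forward is polyhomogeneous on an iterated blow-up of $X_1\times X_3$. On an iterated blow-up, $\omega_1\omega_3$ lifts to a boundary
monomial times a smooth positive density, so we may divide by it.
\end{proof}

We end with three examples, the first two written in local coordinates.

\begin{ex}[A saddle]
For $t=u_1u_2$ the least invariant is $(\frac12,\frac12)$, and $N$ is generated by $t$ in degree $1$. The range is cut at $0$, so that $t=\pm\rho$, and the weighted blow-up is $u_i=r\hat u_i$,
$\rho=r^2\hat\rho$. The graph becomes $\hat\rho=\pm\hat u_1\hat u_2$. This is the plane blown up at the origin and cut along the axes. Two hypersurfaces meet over $\rho=0$, which accounts for the
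logarithm in the push-forward.
\end{ex}

\begin{ex}[A cusp]
For $(t_1,t_2)=(u_1^3-u_1u_2,u_2)$ the least invariant is $(1,\frac13)$, with $y_1=u_2-t_2$ and $y_2=u_1$. The filtration $N$ is generated by $t_1$ in degree $1$ and $t_2$ in degree $\frac23$. So
the invariant recovers the familiar weights $(3,2)$ on the range.
\end{ex}

\begin{ex}[A map without a resolution]
A smooth function on the circle which has a resolution is a submersion outside the image of $\pa\wt X$, which is a finite set. A function with infinitely many critical points therefore has none, and
some hypothesis of analyticity or genericity is needed in Theorems A and B.
\end{ex}

\end{document}
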